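\documentclass[11pt,a4paper]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathpazo,microtype}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\crs}{\operatorname{cr}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\smallskip\par\noindent}

\begin{document}

\noindent{\Large\bfseries The shortest $k$-geodesics on closed hyperbolic surfaces}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract.}
On a hyperbolic surface with a cusp, the shortest closed geodesics with at least $k$ self-intersections are eventually corkscrews. This article treats closed surfaces. We show that on every closed hyperbolic surface these geodesics have length $c\sqrt{k}+O(1)$ and that, taken together over all $k$, they lie in a closed set of Hausdorff dimension $1$. For an open set of surfaces we compute the constant $c$ and the limit of the geodesics.

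\section{Introduction}

How short can a closed geodesic be if it has to cross itself many times? The systematic study of this question began with Basmajian \cite{Bas93,Bas13}. Call a primitive closed geodesic with at least $k$ self-intersections a {\it $k$-geodesic}, and let $s_k(X)$ be the length of a shortest one on an orientable hyperbolic surface $X$.

When $X$ has a cusp and $k$ is large, Vo \cite{Vo} showed that the shortest $k$-geodesics are corkscrews, which collect their crossings by winding around a cusp. Basmajian, Parlier and Vo \cite{BPV} used this to prove that the minimum of $s_k$ over all surfaces is $2\operatorname{arccosh}(2k+1)$ for large $k$, and Shen \cite{Shen} lowered the threshold.

Much less is known on a closed surface. There $s_k(X)$ is of order $\sqrt k$ \cite{Bas13}, and Chen \cite{Chen} recently bounded it by $\sqrt k+O(k^{1/4})$ times the length of the shortest figure eight. As for the geodesics themselves, two guesses are natural. They might spread over the surface, since a typical geodesic also has quadratically many crossings \cite{Lalley}. Or they might wind around finitely many short curves, as corkscrews and the known constructions do. Both guesses turn out to be wrong on every closed surface.

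Write $\crs(\gamma)$ for the number of self-intersections of $\gamma$, and set
$$
A(X)=\inf_\gamma \frac{\ell(\gamma)^2}{2\crs(\gamma)}.
$$

\begin{theorem}\label{thm:main}
Let $X$ be a closed orientable hyperbolic surface.
\begin{enumerate}
\item There is a constant $C$ such that, for all $k\geq 1$,
$$\sqrt{2A(X)\,k}\;\leq\; s_k(X)\;\leq\;\sqrt{2A(X)\,k}+C.$$
\item The union, over all $k$, of all shortest $k$-geodesics is nowhere dense in $X$. Its closure has Hausdorff dimension $1$.
\item If $\gamma_k$ is a shortest $k$-geodesic, then every accumulation point of the geodesic currents $\gamma_k/\ell(\gamma_k)$, as $k\to\infty$, has zero entropy. None is supported on finitely many closed geodesics.
\end{enumerate}
\end{theorem}

The second statement is the conclusion of the Birman--Series theorem \cite{BS} for simple geodesics. In this sense the geodesics which cross themselves the most are as sparse as those which do not cross themselves at all. In the first statement, the leading term is a soft consequence of the theory of currents, and the content is the bounded error. It implies that $\crs(\gamma_k)=k+O(\sqrt k)$ (compare \cite{EP}).

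The number $1/A(X)$ is Torkaman's invariant $I_\Delta(X)$. She showed that $I_\Delta\geq I/2$, where $I(X)$ is the supremum of $i(\alpha,\beta)/\ell(\alpha)\ell(\beta)$ over pairs of closed geodesics, and asked whether equality always holds \cite{Torkaman}. We will see that it never does (Corollary \ref{cor:first}).

We do not have a formula for $A(X)$ in general. We do have one when the short geodesics of $X$ lie in a suitable one-holed torus, and it shows what takes the place of the corkscrew.

\begin{theorem}\label{thm:torus}
There is a constant $\ell_0$ with the following property. Let $T$ be a one-holed torus with geodesic boundary, containing two simple closed geodesics of length greater than $\ell_0$ which meet once, at an angle greater than $\pi/4$. There is $R(T)$, locally bounded in $T$, such that if a closed surface $X$ contains $T$ and all its closed geodesics of length at most $R(T)$ lie in $T$, then
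$$
A(X)=\sum_\alpha \kappa_\alpha\,\ell(\alpha),\qquad
\kappa_\alpha=\log\left(1+\frac{\cosh^2(\ell(\partial T)/4)}{\sinh^2(\ell(\alpha)/2)}\right),
$$
and the shortest $k$-geodesics of $X$ satisfy
$$
\sqrt{A(X)/2k}\;\gamma_k\;\longrightarrow\;\sum_\alpha\kappa_\alpha\,\alpha
$$
as currents. Both sums run over all simple closed geodesics in the interior of $T$. The hypotheses hold on non-empty open subsets of moduli spaces of arbitrarily large genus.
\end{theorem}

The numbers $\kappa_\alpha$ measure the corners of the norm ball of McShane and Rivin \cite{MR}. For a cusped torus they appear in an identity of Hines \cite{Hines}. For word length on a one-holed torus, the maximal number of self-intersections was found by Chas and Phillips \cite{CP}.

Section 2 collects preliminaries and Section 3 outlines the argument. Sections 4 and 5 prove Theorem \ref{thm:main}, and Section 6 proves Theorem \ref{thm:torus}.

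\section{Preliminaries}

Throughout, $X=\Hy/\Gamma$ is closed and orientable, and $A=A(X)$. Until Section 6, $C$ denotes a constant which may change from line to line and depends only on $X$ and on the coding fixed in Section 4.

We use Bonahon's geodesic currents \cite{Bonahon}. A current is a $\Gamma$-invariant Radon measure on the space of geodesics of $\Hy$, or equivalently a finite measure on $T^1X$ invariant under the geodesic flow and the flip. The geodesics in its support are its {\it leaves}. Length $\ell$ and intersection number $i$ extend continuously to currents, the currents of length $1$ form a compact set, and weighted closed geodesics are dense. So are currents without atoms \cite{Sigmund}. Atoms are closed geodesics, and by recurrence a current without atoms gives no mass to the geodesics through a given point of $\Hy\cup\partial\Hy$. The Liouville current $\LL=dx\,dy/(x-y)^2$ satisfies $i(\LL,\nu)=\ell(\nu)$.

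We put $\crs(\nu)=\frac12 i(\nu,\nu)$, which extends the self-intersection number. A {\it multicurve} is a finite sum of closed geodesics, possibly crossing or repeated. For a geodesic arc $c$, we write $i(\nu,c)$ for the mass of the geodesics crossing a lift of $c$, and $\crs(c)$ for its number of transverse self-crossings. Every current satisfies
\begin{equation}\label{eq:basic}
\crs(\nu)\leq \ell(\nu)^2/2A.
\end{equation}
By compactness, equality holds for some $\mu\neq0$. We scale it so that
$$\ell(\mu)=i(\mu,\mu)=A$$
and call such a current {\it optimal}.

A {\it box} is the set $I\times J$ of geodesics going from $I$ to $J$, where $I,J\subset\partial\Hy$ are disjoint closed arcs, both ordered counterclockwise. Two geodesics $(x,y)$ and $(x',y')$ of a box, with $x<x'$, cross exactly when $y<y'$. If their four endpoints are distinct, they are opposite corners of a smaller box, which they {\it span}. When they cross at angle $\theta$, this box has Liouville measure $-2\log\cos(\theta/2)$, an increasing function of $\theta$.

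Boxes measure the effect of cutting and pasting. The following is a form of the cross-ratio description of currents used by Otal \cite{Otal}. We write $g^+$ and $g^-$ for the attracting and repelling fixed points of $g$.

\begin{lemma}\label{lem:swap}
Let $g,h,gh\in\Gamma$ be non-trivial, and suppose that $(g^-,(gh)^+)$ and $(h^{-1}g^-,h^+)$ span a box $B$. For every current $\xi$,
$$
i(\xi,gh)-i(\xi,g)-i(\xi,h)=\pm 2m,\qquad \xi(\operatorname{int}B)\leq m\leq\xi(B).
$$
The sign is negative if these two geodesics cross, and positive otherwise.
\end{lemma}

\begin{proof}
Both bounds pass to limits, so we may assume that $\xi$ has no atoms. For a geodesic $G$, let $s_G$ be the indicator function of one of its sides. For $p,q\in\Hy$ and $y\in\partial \Hy$ put
$$
b_y(p,q)=\int \big(|s_G(p)-s_G(y)|-|s_G(q)-s_G(y)|\big)\,d\xi(G).
$$
The integrand vanishes unless $G$ separates $p$ from $q$. This is an invariant cocycle, so $b_{f^+}(p,fp)$ does not depend on $p$. Taking $p$ on the axis of $f$ shows that it equals $i(\xi,f)$. With $f=gh$, which sends $h^{-1}p$ to $gp$, the left side of the statement is therefore
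$$
(b_{f^+}-b_{h^+})(h^{-1}p,p)+(b_{f^+}-b_{g^+})(p,gp).
$$
Moreover $(b_y-b_{y'})(p,q)=2\int(s_G(q)-s_G(p))(s_G(y)-s_G(y'))\,d\xi$. Let $p\to g^-$. The second term tends to $0$, and the first tends to $\pm2\xi(B)$ with the stated sign.
\end{proof}

If the axes of $g$ and $h$ cross, then $(gh)^+$ lies strictly between $g^+$ and $h^+$, and $h^{-1}g^-$ lies strictly between $g^-$ and $h^-$. In that case
\begin{equation}\label{eq:inside}
B \text{ lies in the box spanned by the two axes and contains neither axis.}
\end{equation}

\begin{lemma}\label{lem:closing}
For every geodesic arc $c$ there is a primitive closed geodesic $\hat c$, one period of which follows $c$ with endpoints at bounded distance, such that $|\ell(\hat c)-\ell(c)|\leq C$ and, for all currents $\nu$,
$$
i(\nu,\hat c)\geq i(\nu,c)-C\ell(\nu),\qquad \crs(\hat c)\geq\crs(c)-C(\ell(c)+1).
$$
\end{lemma}

\begin{proof}
We may assume that $c$ is long. Lift it to $[p,q]$, with $p$ in a fixed fundamental domain, and choose $g$ with $gp$ at bounded distance from $q$. The axis of $g$ passes at bounded distance from $p$ as soon as $gp$ and $g^{-1}p$ make a definite angle at $p$. This is arranged, as usual, by multiplying $g$ on the right by an element of a fixed finite set. In the same way we find $z$ in a fixed finite set, not commuting with $g$, such that $gz^2$ also has both properties.

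One of $g$ and $gz^2$ is primitive. Otherwise $u^nz^2=v^m$ with $g=u^n$ and $n,m\geq2$. The group $\langle u,v,z\rangle$ has rank at most $3$, so it has infinite index and is free. In a free group such a relation forces $u$ and $z$ to commute \cite{LS}.

Now join the ends of $[p,q]$ to those of a period of the axis by two bounded segments. A geodesic crossing $[p,q]$ meets one of the other three sides, which gives the first inequality. A lift of $c$ may instead end in the convex hull of the four sides, but only $O(\ell(c))$ lifts do. Hence $2\crs(c)\leq i(\hat c,c)+C\ell(c)$, and the second inequality follows from the first.
\end{proof}

\section{Sketch of proof}

The plan is to understand optimal currents first, and then to approximate them by closed geodesics. The point of view comes from ergodic optimization \cite{Jenkinson}, although our functional is quadratic rather than linear.

\step{The first variation}
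Reconnecting two leaves of an optimal current $\mu$ changes length by twice the Liouville measure of the box they span. It changes the number of crossings by twice the $\mu$-measure of that box. So $\mu\geq\LL$ on boxes spanned by crossing leaves, and $\mu\leq \LL$ on boxes spanned by disjoint leaves. This already excludes finite sums of closed geodesics.

\step{The second variation}
If the support of $\mu$ had positive entropy, some small box would contain a large grid of leaves. By the first variation, $\mu$ would be comparable to $\LL$ on the cells of the grid. There would then be enough mass to move towards the diagonal, where leaves cross pairwise. The quadratic gain beats all the errors, which is a contradiction. The local problem resembles that of comparing Kendall's and Spearman's rank correlations \cite{SPT}.

\step{Rounding}
Zero entropy means that $N\mu$ is described very accurately by only $N^{o(1)}$ numbers. We round them to integers and connect the resulting strands so that nearby ones all cross. This gives a multicurve, whose components can be merged at the cost of one crossing each. The bounded error follows. In turn it forces long segments of shortest $k$-geodesics to behave like leaves of optimal currents.

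\step{The torus}
In the setting of Theorem \ref{thm:torus}, it never pays for a leaf to follow a simple closed geodesic and then leave on the side from which it came. By induction along the Farey tree, $\mu$ is a superposition of measured laminations. For such currents $\crs$ is the area of a plane convex body, and Minkowski's inequality finishes the proof.

\section{The structure of optimal currents}

Fix an optimal current $\mu$. Applying \eqref{eq:basic} to $\mu+t\nu$ for small $t>0$ gives
$$
D(\nu):=\ell(\nu)-i(\mu,\nu)\geq0\quad\text{for all currents }\nu,\qquad D(\mu)=0.
$$
Let $K=K_\mu\subset T^1X$ be the closure of the union of the supports of all $\nu$ with $D(\nu)=0$. It contains the support of $\mu$.

\begin{lemma}\label{lem:boxes}
Let $P$ and $Q$ be lifts of orbits in $K$ which span a box $B$. If they are disjoint, then $\mu(\operatorname{int}B)\leq\LL(B)$. If they cross, then $\mu(B\setminus\{P,Q\})\geq\LL(B)$.
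\end{lemma}

\begin{proof}
We first show that $P$ is a limit of axes of elements $g_n$ with $\ell(g_n)\to\infty$ and $D(g_n)\to0$. As $D\geq0$, almost every ergodic component of a current with $D=0$ also has $D=0$. So it suffices to treat a dense set of leaves of an ergodic $\nu$ with $D(\nu)=0$.

If $\nu$ is a closed geodesic, we take powers. We make this choice whenever $P$ is an atom of $\mu$. Otherwise, take a non-periodic vector in the support of $\nu$ whose footpoint lies on no closed geodesic. Cut a typical orbit at its visits to a small transversal through this vector. Each resulting arc $c$ is long and nearly closed. It gives an element $g$ with axis close to the lifted vector and with $D(g)\leq\ell(c)-i(\mu,c)+\varepsilon$. Here $\varepsilon\to0$ as the transversal shrinks, because $\mu$ gives no mass to the geodesics through the footpoint. By the ergodic theorem, $\ell(c)-i(\mu,c)$ has average $0$ over these arcs. So some $g$ has $D(g)\leq2\varepsilon$.

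Choose $h_n$ for $Q$ in the same way. Then $(g_n^-,(g_nh_n)^+)\to P$ and $(h_n^{-1}g_n^-,h_n^+)\to Q$, so the boxes $B_n$ of Lemma \ref{lem:swap} converge to $B$. That lemma gives
$$
0\leq D(g_nh_n)=\pm2\big(\LL(B_n)-m_n\big)+o(1),\qquad \mu(\operatorname{int}B_n)\leq m_n\leq\mu(B_n).
$$
Both statements follow in the limit. In the crossing case, \eqref{eq:inside} shows that an atom at $P$ or $Q$ never lies in $B_n$.
\end{proof}

\begin{corollary}\label{cor:first}
The current $\mu$ is not supported on finitely many closed geodesics, and $K\neq T^1X$. Moreover $I_\Delta(X)>I(X)/2$.
\end{corollary}

\begin{proof}
Suppose that $\mu$ is supported on finitely many closed geodesics, and take leaves $P,Q$ crossing at the smallest angle. Their box contains a third leaf. Distinct lifts of closed geodesics share no endpoint, so this leaf is interior to the box. It crosses $P$ at a smaller angle, a contradiction.

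If $K=T^1X$, then Lemma \ref{lem:boxes} applies to every box, and $\mu=\LL$. An argument of Katok \cite{Katok} shows that $\LL$ is not optimal. Multiply the metric by $e^{2u}$, with $u$ non-constant and small enough that the curvature stays negative. The Liouville current $\LL'$ of the new metric computes its lengths, and $i(\LL',\LL')=\frac\pi2\int_X e^{2u}$ \cite{Otal}. Thus $i(\LL',\gamma)\leq\int_\gamma e^u$ for closed geodesics $\gamma$, and by density $\ell(\LL')=i(\LL',\LL)\leq\frac\pi2\int_X e^u$. By the Cauchy--Schwarz inequality,
$$\ell(\LL')^2/i(\LL',\LL')<\tfrac\pi2\operatorname{Area}(X)=\ell(\LL)^2/i(\LL,\LL).$$

Finally, take currents $\nu_1,\nu_2$ of length $1$ with $i(\nu_1,\nu_2)=I(X)$. If $I=2/A$, then \eqref{eq:basic} forces both to be measured laminations and $\nu_1+\nu_2$ to be optimal up to scale. Take crossing leaves $P,Q$ and their box $B$. Leaves of measured laminations do not spiral, so $\partial B\setminus\{P,Q\}$ has no mass. Hence some leaf is interior to $B$ and crosses both $P$ and $Q$. Two laminations cannot contain three pairwise crossing leaves.
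\end{proof}

\step{Coding}
Since $K$ is a proper subset, it can be coded without ambiguity (compare \cite{Bowen}). We give the construction because we need to keep track of crossings.

The endpoints of rays which are dense in $T^1X$ form a dense subset of $\partial\Hy$. No orbit of $K$ ends at such a point. Call {\it gate} a small section of the flow lying over a box whose sides are at such points. The boundary of a gate misses $K$. Choose finitely many gates, permuted by the flip, which meet every orbit of $K$. We make them disjoint by treating them in turn, cutting each into small gates and sliding these along the flow.

Next cut each gate by a fine grid of lines of the same kind, symmetrically under the flip, and remove thin neighborhoods of these lines. This leaves {\it cells}, arranged in rows and columns separated by definite gaps. For orbits close to $K$, a lifted cell determines the next and the previous lifted gate. The cells are our letters.

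By shadowing, if $m_0$ is large, every sequence whose subwords of $m_0$ letters all occur in $K$ is the itinerary of a unique orbit close to $K$. Let $\Sigma$ be this subshift of finite type. For a word $w$ of $\Sigma$, choose a lift to a string of cells in $T^1\Hy$. Let $[w]$ be the set of oriented geodesics coming from $\Sigma$ which follow this string. For a current $\nu$ carried by $\Sigma$, the masses $\nu(w)$ of these sets define a shift-invariant measure.

Reversing orientation turns $w$ into a word $\bar w$. We have $\bar w\neq w$, since otherwise an element of order two would reverse the lifted string. Fix base points in the cells, and let $\rho(w)=e^{-t}$, where $t$ is the distance between the first and last base points of the lifted string. Up to a bounded factor, $\rho$ is multiplicative under concatenation, and it decays exponentially in the number $|w|$ of letters.

\begin{lemma}\label{lem:coding}
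If $m_0$ is large, the following hold for all words $w$ with $|w|\geq m_0$ and all currents $\nu$ carried by $\Sigma$.
\begin{enumerate}
\item The letters which can follow $w$ are ordered so that, for $a<b$, the forward endpoints of $[wa]$ precede those of $[wb]$. The same holds for preceding letters and backward endpoints, and reversal exchanges the two orders.
\item If $P,Q\in[w]$ span a box $B$, then all geodesics of $\Sigma$ in $B$ belong to $[w]$, and $\LL(B)\leq C\rho(w)$. If their letters differ just before and just after $w$, then $\LL(B)\geq\rho(w)/C$.
\item We have $\ell(\nu)=\frac12\int_\Sigma\psi\,d\nu$, where $\psi$ is a bounded function which varies by at most $C\rho(w)$ among sequences whose future begins with $w$.
\item There is a quadratic form $F_0$ in finitely many of the masses $\nu(z)$, with non-negative coefficients, such that
\begin{equation}\label{eq:cr}
\crs(\nu)=F_0(\nu)+\frac12\sum_{|z|\geq m_0}\ \sum_{a<b,\ a'<b'}\nu(aza')\,\nu(bzb').
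\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The letters following $w$ lie in one gate. Seen from that gate, the backward endpoints of $[w]$ lie in an arc of size $O(\rho(w))$, smaller than the gaps. So these letters lie in one column, and we order them by their rows.

(2) A geodesic in $B$ passes through all the lifted cells of $w$, and each cell determines the next gate. Seen from the first cell, the forward endpoints of $P$ and $Q$ are at distance $O(\rho(w))$. If the letters differ at both ends, the gaps make this distance comparable to $\rho(w)$ and keep the backward endpoints a definite distance apart.

(3) Let $\psi$ be the Busemann cocycle, at the forward endpoint, between the current and the next base point. It is cohomologous to the return time and Lipschitz in the endpoint. The factor $\frac12$ accounts for the two orientations.

(4) Two geodesics which share a long lifted word are very close in the middle of it, and very close geodesics share their letters. By convexity of the distance, two distinct geodesics therefore share at most one maximal word of $m_0$ or more letters, up to reversal. By (1), the sum in \eqref{eq:cr} counts the crossing pairs which share such a word.

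The remaining crossing pairs meet at an angle bounded below, so they can share letters only near their crossing point. They form an open and closed set of pairs of geodesics of $\Sigma$, on which $\Gamma$ acts freely, properly and cocompactly. As this set is totally disconnected, it has a compact open fundamental domain. That domain is a finite disjoint union of products $[z]\times[z']$, which gives $F_0$.
\end{proof}

For large $M$, consider the directed graph whose vertices are the words of $M$ letters and whose edges are the words of $M+1$ letters. A {\it weight} is a real function $x$ on the edges, invariant under reversal, with equal incoming and outgoing sums at each vertex. For a shorter word $z$, let $x(z)$ be the sum of $x$ over the edges beginning with $z$. Put $\|x\|=\sum|x(e)|$.

Let $F_M(x)$ be the right side of \eqref{eq:cr} restricted to $|z|<M$. Let $\ell_M(x)=\frac12\sum x(e)\psi(e)$, where $\psi(e)$ is the value of $\psi$ at some sequence beginning with $e$. Every current carried by $\Sigma$ gives a weight. Conversely, a multicurve in $\Sigma$ is obtained from an integer weight $x\geq 0$ by taking $x(e)$ copies of each edge $e$ and, at each vertex, matching incoming with outgoing copies compatibly with reversal. We call a matched pair a {\it passage}.

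The next lemma is the second variation. For a vertex $z$, let $|\delta|_z$ be the sum of $|\delta(e)|$ over the edges entering $z$ and the edges leaving $z$.

\begin{lemma}\label{lem:second}
If $\delta$ is a weight with $|\delta(e)|\leq\mu(e)/2$ for all $e$, then
$$
F_M(\delta)\leq \frac{\ell_M(\delta)^2}{2A}+C\mathcal E,\qquad \mathcal E=\sum_{|z|=M}|\delta|_z\big(\mu(z)+\rho(z)\big),
$$
with $C$ independent of $M$.
\end{lemma}

\begin{proof}
Approximate $\delta$ by a rational weight with the same support, and $\mu$ by $\sigma/N$, where $\sigma$ is a multicurve in $\Sigma$ and $N\delta$ is integral. Change the weight of $\sigma$ by $\pm N\delta$, by adding and deleting copies of edges. Keep all passages between surviving copies and match the free ends symmetrically. Call the result $\sigma^\pm$. At most $N|\delta|_z$ passages are destroyed at $z$.

The terms of \eqref{eq:cr} omitted from $F_M$ count pairs of strands which merge at a vertex, travel together and then part. Such a pair survives unless it uses a destroyed passage. It is determined by that passage and the simultaneous passage of the other strand. So these terms decrease by at most $\sum_z N|\delta|_z\,\sigma(z)$.

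For the length, an added or deleted copy of $e$ contributes $\psi(e)+O(\rho(e))$. Consider a surviving copy whose future first meets a destroyed passage $j$ steps later, at $z$. Its value of $\psi$ changes by at most $Ce^{-j/C}\rho(z)$, and this is summable in $j$. Hence $\ell(\sigma^\pm)=\ell(\sigma)\pm N\ell_M(\delta)+O(N\mathcal E)$.

Apply \eqref{eq:basic} to $\sigma^\pm/N$ and pass to the limit:
$$
\frac A2+F_M(\mu\pm\delta)-F_M(\mu)-\mathcal E\leq\frac{(A\pm\ell_M(\delta)+C\mathcal E)^2}{2A}.
$$
As $\mathcal E$ is bounded, the average of these two inequalities gives the lemma.
\end{proof}

We now extract a grid from positive entropy. A {\it block} is a word of $R$ letters. A {\it right tree} of depth $j$ and degree $n$ is a non-empty set of strings of $j$ blocks in which every proper initial string is continued by exactly $n$ blocks, its {\it children}. {\it Left trees} are read from right to left.

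\begin{lemma}\label{lem:trees}
Suppose that $K$ has positive topological entropy. There are $h,\tau>0$ such that, for every $J\geq1$, all sufficiently large $R$ and $n=\lceil e^{hR/2}\rceil$, there are arbitrarily long words $w_0$ with the following properties. The word $w_0$ has no period less than or equal to $JR$. There are a left tree $U_0$ and a right tree $V_0$, of depth $J+2$ and degree $n+2$, such that $uw_0v$ occurs in $K$ for all $u\in U_0$ and $v\in V_0$. All their blocks $y$ satisfy
\begin{equation}\label{eq:block}
|\log\rho(y)+\tau R|\leq R/J.
\end{equation}
\end{lemma}

\begin{proof}
Take an ergodic probability measure of entropy $h>0$ on the subshift coding $K$, and let $\tau$ be its mean return time. Consider a random word $uw_0v$, where $|w_0|=m$ and $|u|=|v|=s=(J+2)R$. Let $\varepsilon$ be $1/100$ divided by the number of words of $s$ letters.

Call $v$ {\it good} for $w_0$ if its probability given $w_0$ is at least $\varepsilon$, and if each of its blocks satisfies \eqref{eq:block} and has probability at most $e^{-3hR/4}$ given $w_0$ and the earlier blocks. Define good $u$ symmetrically. Apply the ergodic theorem to the return time and to the information function, and then martingale convergence. For $R$ large and then $m$ large, each of $u$ and $v$ is good with probability at least $9/10$.

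If $H_m$ is the entropy of words of $m$ letters, the mutual information of $u$ and $v$ given $w_0$ is $2H_{m+s}-H_m-H_{m+2s}$. It tends to $0$ as $m\to\infty$, because $H_{m+1}-H_m\to h$. So does the probability that $w_0$ has a period at most $JR$. By Pinsker's inequality we can therefore choose $w_0$ without such a period so that, given $w_0$, each of $u,v$ is good with probability at least $1/2$, and their joint law is within $\varepsilon^2/2$ of the product law. Then $uw_0v$ has positive probability for all good $u$ and $v$.

Call an initial string of $j$ blocks {\it rich} if, given $w_0$ and this string, $v$ is good with probability at least $2^{-j-1}$. The empty string is rich. The rich continuations of a rich string have total conditional probability at least $2^{-j-2}$, and each has probability at most $e^{-3hR/4}$. So there are at least $n+2$ of them when $R$ is large. This yields $V_0$, and likewise $U_0$.
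\end{proof}

\begin{proposition}\label{prop:entropy}
The geodesic flow on $K$ has zero topological entropy.
\end{proposition}

\begin{proof}
Suppose not, and apply Lemma \ref{lem:trees}. We will choose $J$, then $R\geq J$, then $w_0$. The constants below depend on none of them.

Children are ordered by Lemma \ref{lem:coding}(1). Call a child {\it inner} if it is neither first nor last. Extend $w_0$ by one inner child on each side to get a word $w$. Let $U$ and $V$ be the sets of strings of $J$ further inner children, on the left and on the right. Each has $n^J$ elements. Put $r=JR$ and $M=|w|+r$.

\step{Step 1: the masses.}
Let $z=u'wv'$, where $u'$ is a suffix of an element of $U$ and $v'$ is a prefix of an element of $V$. Remove the incomplete blocks at the ends of $z$, and then one more block at each end, to get $z_0$. Extend $z_0$ by its first child on the left and its last child on the right, or the other way around. This gives two disjoint geodesics of $K$ whose box contains $[z]$ in its interior. By Lemmas \ref{lem:boxes} and \ref{lem:coding},
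$$\mu(z)\leq C\rho(z_0)\leq e^{CR}\rho(z).$$
Next complete the blocks of $z$, and extend by the first child on both sides, or by the last child on both sides. This gives two crossing geodesics of $K$ in $[z]$, whose maximal common word has at most $|z|+4R$ letters. The same lemmas give $\mu(z)\geq e^{-CR}\rho(z)$.

Put $\theta=\rho(w)e^{-\tau r}$. By \eqref{eq:block}, there is a constant $C_1$ such that
\begin{equation}\label{eq:masses}
e^{-C_1R}\theta\leq\mu(z),\ \rho(z)\leq e^{C_1R}\theta
\end{equation}
for all such $z$ with $M$ or $M+1$ letters.

\step{Step 2: the perturbation.}
Number the elements of $U$ and of $V$ in increasing order, and write $j(u)$ and $j(v)$ for their numbers. Set
$$
\phi(u,v)=t\,n^{-2J}\cos\frac{2\pi(j(u)-j(v))}{n^J},\qquad t=\tfrac12\,\theta e^{-C_1R}n^{J-1}.
$$
All row and column sums of $\phi$ vanish. The word $uwv$ is a path of $r$ edges from the vertex $uw$ to the vertex $wv$. Let $\delta_0$ be the sum of these paths with coefficients $\phi(u,v)$, and let $\delta$ be the sum of $\delta_0$ and its reverse. The vanishing sums make $\delta$ a weight.

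When $w$ is long, an edge contains at most one occurrence of $w$ or $\bar w$. Indeed, two occurrences of the same word would give it a period at most $r$, and the overlap of $w$ with $\bar w$ would equal its own reverse. An edge $u'wv'$ prescribes at least $J-1$ complete blocks of $(u,v)$. By \eqref{eq:masses},
$$
|\delta(e)|\leq t\,n^{1-J}\leq\mu(e)/2
$$
on these edges. So Lemma \ref{lem:second} applies, and $\mathcal E\leq Ctr\theta e^{C_1R}$. Up to $O(\rho(w))$, the value $\psi(u'wv')$ does not depend on $v'$, and its value on the reversed edge does not depend on $u'$. The vanishing sums therefore give $|\ell_M(\delta)|\leq Ctr\rho(w)$.

\step{Step 3: the gain.}
Again by the vanishing sums, $\delta_0(z)=0$ unless $z=u'wv'$ with $u'$ and $v'$ non-empty. In that case it is the sum of $\phi(u,v)$ over all $u$ ending in $u'$ and all $v$ beginning with $v'$. Hence $F_0(\delta)=0$ when $w$ is long, and
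$$
F_M(\delta)=\sum_{u<u_1,\ v<v_1}\phi(u,v)\,\phi(u_1,v_1),
$$
where we omit the terms in which the common suffix of $u,u_1$ and the common prefix of $v,v_1$ have $r$ or more letters in total. For $J\geq2$, the omitted terms contribute $O(t^2/n)$. As $n\to\infty$, the quotient $F_M(\delta)/t^2$ therefore tends to
$$
\int_{\substack{0<x<x'<1\\0<y<y'<1}}\cos2\pi(x-y)\,\cos2\pi(x'-y')\,dx\,dy\,dx'dy'=\frac1{8\pi^2}.
$$
For large $R$, Lemma \ref{lem:second} now gives
$$
t^2/100\leq C\big(tr\rho(w)\big)^2+Ctr\theta e^{C_1R}.
$$
For long $w_0$ the first term on the right is less than $t^2/200$. We are left with $n^{J-1}\leq CJR\,e^{2C_1R}$. This is false if $(J-1)h>4C_1$ and $R$ is large.
\end{proof}

\section{From currents to closed geodesics and the main result}

We keep $\mu$ and its coding, and begin by approximating multiples of $\mu$ by multicurves.

\begin{lemma}\label{lem:round}
For every large real $N$ there is a multicurve $\sigma$ with
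$$|\ell(\sigma)-AN|\leq N^{o(1)}\quad\text{and}\quad \crs(\sigma)\geq\ell(\sigma)^2/2A-N^{o(1)}.$$
\end{lemma}

\begin{proof}
Choose $M=O(\log N)$ so that $\rho\leq N^{-2}$ on words of at least $M$ letters. A current with weight $x$ then has length $\ell_M(x)+O(N^{-2}\|x\|)$. Define
$$
F^+(x)=F_M(x)+\frac12\sum_{|z|=M}\sum_{a<b}x(az)\,x(bz),\qquad \Psi(x)=F^+(x)-\frac{\ell_M(x)^2}{2A}.
$$
The form $F^+$ counts every pair of strands merging at a vertex as a crossing. So it bounds $\crs$ from above, and $\Psi(N\mu)\geq-C$.

For each integer weight $x\geq0$ this bound is attained. Number the copies of each edge, compatibly with reversal. At each vertex, order the incoming copies by letter and then by number, do the same for the outgoing copies, and match them in increasing order. Two strands which merge keep their order until they part, and they do part because they are periodic. By \eqref{eq:cr}, the resulting multicurve $\sigma_x$ has $\crs(\sigma_x)=F^+(x)$. Applying \eqref{eq:basic} to it, and using homogeneity and density, we get
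$$\Psi(x)\leq CN^{-2}\|x\|^2\quad\text{for all weights }x\geq0.$$

By Proposition \ref{prop:entropy}, the number $E$ of edges which occur in $K$ is $e^{o(M)}=N^{o(1)}$. Write the weight of $N\mu$ as $\sum t_jx_j$ with $t_j>0$, where each $x_j$ is the sum of a simple directed cycle and its reverse. At most $E$ terms are needed, since each can be chosen to exhaust an edge. Put $y=\sum\lfloor t_j\rfloor x_j$ and $\delta=N\mu-y$. Then $\delta\geq0$ and $\|\delta\|\leq2E^2$. As $F^+(\delta)\geq0$, we have $\Psi(\delta)\geq-CE^4$. The parallelogram law gives
$$
\Psi(y)=2\Psi(N\mu)+2\Psi(\delta)-\Psi(N\mu+\delta)\geq-CE^4.
$$
So $\sigma=\sigma_y$ has the required properties.
\end{proof}

The next lemma is a version of a theorem of Arenas and Neumann-Coto \cite{ANC}, who also smooth a crossing of extremal angle. We include a proof since our multicurves have multiplicities.

\begin{lemma}\label{lem:merge}
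Let $\sigma$ be a sum of primitive closed geodesics in which two distinct geodesics cross. Then two of the summands can be replaced by one primitive closed geodesic so that length decreases and $\crs$ decreases by at most $1$.
\end{lemma}

\begin{proof}
Among the crossings between distinct geodesics of $\sigma$, take one of smallest angle $\theta$, between $\alpha$ and $\beta$ at a point $p$. Orient $\alpha$ and $\beta$ to make the angle $\theta$, and replace one copy of each by the geodesic $\gamma$ homotopic to their concatenation $Z$ at $p$. Length decreases.

Consider the box spanned by the two lifts through a lift of $p$. Any other leaf of $\sigma$ in it would cross both at a smaller angle, and would project to a geodesic different from $\alpha$ or from $\beta$. So there is none. By Lemma \ref{lem:swap} and \eqref{eq:inside}, $i(\xi,\gamma)=i(\xi,\alpha+\beta)$ for every summand $\xi$. It remains to show that $\gamma$ is primitive and that $\crs(\gamma)\geq\crs(\alpha+\beta)-1$.

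Distinct lifts of $Z$ are broken geodesics with no common segment. In either direction of travel, they turn by $\theta$ to the left (say) when passing from $\alpha$ to $\beta$, and by $\theta$ to the right when passing back. By the Gauss--Bonnet theorem they are embedded. Suppose that two of them bound a disk, with interior angles $\varphi_1,\varphi_2$ at the two common points. The total turning at the other corners is at most $\theta$ times the number of common points at which the boundary changes between $\alpha$ and $\beta$. At such a point $\varphi_j\geq\theta$. The area of the disk is this total turning minus $\varphi_1+\varphi_2$, so it is not positive. Hence two lifts meet at most once.

Two lifts with a common endpoint at infinity are invariant under a common hyperbolic element, so they are disjoint. If $\gamma$ were a proper power $u^m$, then $u$ would thus move a lift of $Z$ strictly to one side of itself while $u^m$ preserves it, which is absurd. So $\gamma$ is primitive. Also, lifts which cross have linked endpoints, so every crossing of $Z$ is a crossing of $\gamma$. Finally, $Z$ keeps all the crossings of $\alpha+\beta$ except the chosen one. Indeed, a further strand through $p$ avoids the two sectors of angle $\theta$, so it crosses both corners of $Z$.
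\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) The lower bound is \eqref{eq:basic}. For the upper bound, let $L$ be large and take the multicurve of Lemma \ref{lem:round} with $AN=L+\sqrt L$. Call its length $L_0$. It has $O(L)$ summands. Apply Lemma \ref{lem:merge} until distinct geodesics are disjoint, and let $L_1\geq L_2\geq\cdots$ be their lengths counted with multiplicity. We have lost $O(L)$ crossings, so \eqref{eq:basic}, applied to each of these disjoint pieces, gives
$$L_0^2-CL\leq\sum_{j\geq1} L_j^2\leq L_0L_1.$$
Thus $L_1\geq L_0-C$, and the other pieces have bounded total length. The longest piece is therefore a closed geodesic, perhaps not primitive, with at least $L_1^2/2A-CL$ transverse crossings.

Put $t=L_1-L$, which lies between $0$ and $2\sqrt L$. By averaging, some subarc of length $t$ is involved in a proportion at most $2t/L_1$ of the crossings. Its complement $c$ has length $L$, and
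$$\crs(c)\geq\frac{L_1^2-2tL_1}{2A}-CL=\frac{L^2-t^2}{2A}-CL.$$
By Lemma \ref{lem:closing}, $\hat c$ is primitive, has length at most $L+C$, and has at least $L^2/2A-CL$ self-intersections. Taking $L$ to be $\sqrt{2Ak}$ plus a large constant proves (1).

(3) By (1), every accumulation point of $A\gamma_k/\ell(\gamma_k)$ is optimal. Apply Proposition \ref{prop:entropy} and Corollary \ref{cor:first}.

(2) Let $\Omega\subset T^1X$ be the closure of the union of all shortest $k$-geodesics. We claim that it has zero topological entropy. Otherwise it carries an ergodic measure of positive entropy. Let $\nu$ be the associated current of length $1$, and let $v\in\Omega$ be a vector whose orbit equidistributes for this measure. As $v$ is not periodic, it is a limit of vectors $v_j$ tangent to shortest $k_j$-geodesics $\beta_j$, of lengths $L_j\to\infty$. We may assume that $A\beta_j/L_j$ converges to an optimal current, which we again call $\mu$.

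Fix $t$, and let $c_j$ and $c$ be the arcs of length $t$ starting at $v_j$ and $v$. The arc $\beta_j\setminus c_j$ has at least $\crs(\beta_j)-i(\beta_j,c_j)$ crossings. Close it up with Lemma \ref{lem:closing}. By (1) and \eqref{eq:basic},
$$
\frac{(L_j-C)^2}{2A}-i(\beta_j,c_j)-CL_j\leq\frac{(L_j-t+C)^2}{2A}.
$$
Multiplying by $A/L_j$ and letting $j\to\infty$ gives $i(\mu,c)\geq t-C$. Hence $D(\hat c)\leq C$, with $C$ independent of $t$. As $t\to\infty$ we have $\hat c/t\to\nu$, so $D(\nu)=0$. Thus $\nu$ is supported in $K_\mu$, contradicting Proposition \ref{prop:entropy}.

Zero entropy means that $\Omega$ is covered by $e^{o(t)}$ sets, in each of which the orbits stay within a fixed small distance during $[-t,t]$. Each such set projects into the $Ce^{-t}$-neighborhood of a bounded geodesic arc. So the projection of $\Omega$ is covered by $e^{t+o(t)}$ disks of radius $e^{-t}$. It is closed and has Hausdorff dimension $1$, and hence it is nowhere dense.
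\end{proof}

\section{Optimal currents in a one-holed torus}

Let $T\subset X$ be as in Theorem \ref{thm:torus}, let $a$ and $b$ be the two given geodesics, and let $\mu$ be an optimal current on $X$. From now on $C$ is an absolute constant and $\ell_0$ is large.

Any basis $(c,d)$ of $\pi_1(T)$ is represented by a spine with two loops crossing at one vertex. Geodesics in $T$ are then reduced words, and we write $\nu(z)$ for the mass of the leaves containing a given segment $z$ of the Cayley tree. For the basis $(a,b)$, a reduced word is a broken geodesic with long pieces and angles bounded below. So if $\tau$ is the total mass of turns from $a^{\pm1}$ to $b^{\pm1}$ or back, then
\begin{equation}\label{eq:broken}
\ell(\nu)\geq\ell(a)\nu(a)+\ell(b)\nu(b)-C\tau\geq(\ell_0-C)\big(\nu(a)+\nu(b)\big).
\end{equation}
In particular we may assume that the systole of $X$ is at least $1$.

\begin{lemma}\label{lem:inT}
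If $R=R(T)$ is large enough, then $\mu$ is supported in $T$.
\end{lemma}

\begin{proof}
The current $\ell(b)a+\ell(a)b$ shows that $A\leq2\ell(a)\ell(b)$. Put $s=4\sqrt{\ell(a)\ell(b)}$, and let $T'$ be the closed $(s+1)$-neighborhood of $T$. A geodesic loop shorter than $2s$ is based within $s+1$ of its closed geodesic. So for $R\geq2s$, the injectivity radius outside $T'$ is at least $s$. A leaf crossing an arc of length $s/2$ there spends length at least $s$ in an embedded disk, so the mass of such leaves is at most $A/s\leq s/8$. Hence an arc of length $t\geq s/2$ outside $T'$ has intersection at most $t/2$ with $\mu$.

Let $C_T$ denote constants depending only on $T$, locally uniformly. An orthogeodesic outside $T$, closed up by a bounded essential arc in $T$, gives a curve which is not homotopic into $T$. So every excursion out of $T'$ has length at least $R-C_T$. An arc of length $t$ inside $T'$ can be closed up in $\pi_1(T)$ as in Lemma \ref{lem:closing}. Since $D\geq0$, it has intersection at most $t+C_T$ with $\mu$.

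For large $R$, the excursions outweigh these constants. Then any ergodic component of $\mu$ which leaves $T'$ has $D>0$, whereas $D(\mu)=0$. Finally, a complete geodesic in $T'$ lies in $T$.
\end{proof}

The bases of {\it level} $0$ are $(a,b)$ and $(a,b^{-1})$. Each basis $(c,d)$ of level $n$ has two children of level $n+1$, namely $(c,cd)$ and $(cd,d)$. A current is {\it positive} in $(c,d)$ if its leaves, suitably oriented, are spelled with $c$ and $d$ only. We write $|c|$ for word length in $a$ and $b$.

Let $I^\pm$ be the arc between $c^\pm$ and $d^\pm$, and put $\omega=|I^-||I^+|$, using visual measure from the crossing point of the axes of $a$ and $b$. By the angle condition, $\LL$ is comparable to the product measure on $I^-\times I^+$. Moreover $c^{\pm1}$ maps $I^\pm$ into itself with derivative at most $\eta^{|c|}$, where $\eta=Ce^{-\ell_0}$, and likewise for $d$. By induction on the level,
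\begin{equation}\label{eq:omega}
\omega\leq C\eta^{|cd|-2}.
\end{equation}

An {\it exchange} cuts two strands of an oriented multicurve at the vertex and interchanges their futures. When the words stay reduced, it replaces $g$ and $h$ by $gh$, or conversely. The box of Lemma \ref{lem:swap} is then bounded by the pasts and futures of the two strands, read before or after the exchange. For a positive multicurve in which both cuts follow the same letter, the length therefore changes by at most $C\eta\omega$.

We consider two settings at once.
\begin{itemize}
\item[(I)] The current $\nu$ is any current in $T$, $\alpha=a$, and we put $\omega=1$. The {\it runs} are the subwords $a^n$ of $b^{\pm1}a^nb^{\pm1}$, with $n\geq1$. A run is {\it returning} if the two signs differ.
\item[(II)] The current $\nu$ is positive in a basis $(c,d)$ of some level, and $\alpha=cd$. The {\it runs} are the maximal finite alternating subwords with at least two letters. The {\it returning} ones are the middle parts of $c(cd)^nd$ and $d(dc)^nc$.
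\end{itemize}
In both settings, a returning run follows $\alpha$ for $n$ periods and leaves on the side from which it came. Along a leaf, returning runs alternate between the two sides. Put $p=\nu(\alpha)$, let $q$ be the total mass of runs, and let $2r$ be the mass of returning runs.

\begin{lemma}\label{lem:runs}
In either setting, let $\nu$ be a multicurve with rational weights. There is a current $\nu'$ in the same setting, with the same mass on each letter, such that
$$
\ell(\nu')\leq\ell(\nu)+C\eta\omega r,\qquad \crs(\nu')\geq\crs(\nu)+r(p-7q).
$$
\end{lemma}

\begin{proof}
Scale to integer weights. In setting (I), take each curve with both orientations. First shorten each returning run to one period by an exchange which splits off $\alpha^{n-1}$. This does not increase length.

Next pair each returning run with an equally oriented one on the other side. Exchange at the marked places (symmetrically for runs of $a^{-1}$):
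$$
\text{(I)}\quad b^{-1}a|b,\ \ ba|b^{-1}\ \longrightarrow\ b^{-1}a|b^{-1},\ \ ba|b;
\qquad
\text{(II)}\quad ccd|d,\ \ dd|cc\ \longrightarrow\ ccd|cc,\ \ dd|d.
$$
Each of these $r$ exchanges adds at most $C\eta\omega$ to the length and leaves the other runs unchanged. The result $\nu'$ has no returning runs, the same $p$, and no larger $q$.

Put $\xi=(\nu+\nu')/2$, so that $\crs(\nu')-\crs(\nu)=i(\xi,\nu')-i(\xi,\nu)$. We follow $i(\xi,\cdot)$ through the exchanges with Lemma \ref{lem:swap}. Let $p_1$ and $p_2$ be the total numbers of periods in the returning runs of $\nu$ on the two sides. Then $p_1+p_2\leq p+q$. When a run on side $j$ is shortened, every leaf of $\xi$ in the box has a returning run on that side which contains the retained period. So the box has $\xi$-measure at most $p_j/2$, and the loss is at most $p_j$.

An exchange of the second kind turns disjoint strands into crossing ones. The interior of its box contains all leaves reading $aa|a$ in setting (I), or $dcd|cd$ in setting (II). These have $\xi$-measure at least $p-3q$. The net gain per pair of runs is thus at least $2(p-3q)-(p+q)$.
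\end{proof}

\begin{proposition}\label{prop:farey}
For every $n$, the current $\mu$ is a sum of currents, one positive in each basis of level $n$.
\end{proposition}

\begin{proof}
By \eqref{eq:basic}, a modification of $\mu$ which adds at most $\Delta\in[0,2A]$ to its length adds at most $2\Delta$ to $\crs$. All the values of $\Delta$ below are $O(q)$, so they are at most $2A$ by \eqref{eq:broken}.

Suppose that $\mu=\nu+\zeta$, where $\nu$ is in one of our settings and $i(\cdot,\zeta)$ depends, in that setting, only on the masses of the letters. Suppose also that $\nu$ has returning runs. Approximate $\nu$ by multicurves, for which $r$ stays bounded below, and apply Lemma \ref{lem:runs}. In the limit we get
\begin{equation}\label{eq:pq}
p\leq7q+C\eta\omega.
\end{equation}
We will contradict this inequality at each level.

\step{Level $0$.}
Take $\nu=\mu$ in setting (I). At the vertex, let $x$ and $y$ be the masses of $aa$ and $bb$, and let $\tau_1,\dots,\tau_4$ be those of the four turns in cyclic order. Then $\sum\tau_j=2q$, $\mu(a)=x+q$ and $\mu(b)=y+q$. Two crossing leaves either meet only at a vertex, as $aa$ and $bb$, or share a segment with two ends. Hence
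$$
\crs(\mu)\leq xy+\tfrac12\big[2q(x+y)+(\tau_1+\tau_3)(\tau_2+\tau_4)\big]\leq\mu(a)\mu(b)-q^2/2.
$$
Comparing $\mu$ with $\mu(a)a+\mu(b)b$ and using \eqref{eq:broken}, we find $q^2\leq Cq$. On the other hand,
$$(\ell_0-C)\big(\mu(a)+\mu(b)\big)\leq A=2\crs(\mu)\leq2\mu(a)\mu(b),$$
so $p=\mu(a)\geq(\ell_0-C)/2$. For large $\ell_0$ this contradicts \eqref{eq:pq}. So there are no returning runs, and the sign of $b$ is constant along each leaf. By symmetry, so is the sign of $a$.

\step{The inductive step.}
Let $\nu$ be the summand of a basis $(c,d)$ of level $n$, and put $\zeta=\mu-\nu$. By induction on the level, the summands of all other bases of level $n$ are positive in $(c,d^{-1})$. Therefore
$$i(\nu,\zeta)=\nu(c)\zeta(d)+\nu(d)\zeta(c).$$
The upper bound here comes from two parallel copies of the spine, and the lower bound from algebraic intersection. Suppose that $\nu$ has returning runs, so that \eqref{eq:pq} holds.

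We first bound $q=\nu(ccd)+\nu(ddc)$. Summing over all positive words $z$, including the empty one, we have
$$
\crs(\nu)=\sum_z\nu(czc)\nu(dzd)\leq\nu(c)\nu(d)-\sum_z\nu(czd)\nu(dzc)\leq\nu(c)\nu(d)-p^2-q^2/2.
$$
The current $\nu(cc)\,c+\nu(dd)\,d+p\,(cd)$ has $\nu(c)\nu(d)-p^2$ crossings. For multicurves, it is obtained from $\nu$ by $q$ exchanges, of $cc|d$ with $dc|c$ and of $dd|c$ with $cd|d$. So its length is at most $\ell(\nu)+C\eta\omega q$. It follows that $q\leq C\eta\omega$.

Next we bound $p$ from below. Order both arcs $I^\pm$ from $c^\pm$ to $d^\pm$. As $cc$ and $dd$ both occur, we can choose a leaf $P$ of $\mu$ which is maximal in $c^{-1}I^-\times cI^+$ for the product order, and a leaf $Q$ which is minimal in $d^{-1}I^-\times dI^+$. They cross, and their box $B$ has $\LL(B)\geq\omega/C$. A word ending in the interior of $I^+$ begins with $c^jd$ or $d^jc$, and similarly for $I^-$. So the only possible leaves of $\zeta$ in $I^-\times I^+$ are the axes of $c$ and $d$. Hence every leaf of $\mu$ in $B\setminus\{P,Q\}$ is a leaf of $\nu$ reading $c|d$ or $d|c$. Lemma \ref{lem:boxes} gives $2p\geq\omega/C$.

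For small $\eta$ these bounds contradict \eqref{eq:pq}. So no leaf of $\nu$ contains both $cc$ and $dd$. Leaves without $dd$ are positive in $(c,cd)$, and leaves without $cc$ are positive in $(cd,d)$.
\end{proof}

Measured laminations in the interior of $T$ are parametrized by $H_1(T;\mathbb R)/\pm1$, with $i=|\det|$. Let $\mathcal S$ be the closed cone of currents $\int\lambda\,dm(\lambda)$, where $m$ is a finite measure on the circle of such laminations of length $1$. Write $\mu_T=\sum\kappa_\alpha\alpha$.

\begin{lemma}\label{lem:identity}
The current $\mu_T$ has finite length, and $i(\mu_T,\xi)=\ell(\xi)$ for all $\xi\in\mathcal S$.
\end{lemma}

\begin{proof}
The bases of level $n$ cut $H_1(T;\mathbb R)$ into cones. Let $f_n$ be the even function which is linear on each cone and equals $\ell$ on the primitive classes spanning it. If such a class $\alpha$ has neighbors $\alpha'$ and $\alpha''$, then $\alpha'+\alpha''=j\alpha$ for some $j\geq0$. Put
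$$\kappa^{(n)}_\alpha=\tfrac12\big(\ell(\alpha')+\ell(\alpha'')-j\ell(\alpha)\big).$$
The functions $f_n$ and $\sum\kappa_\alpha^{(n)}i(\alpha,\cdot)$ bend by the same amount along each ray. Their difference is linear and even, so it vanishes.

The sequence $\kappa_\alpha^{(n)}$ decreases in $n$, because $\ell(cd)\leq\ell(c)+\ell(d)$. For $\alpha=cd$, its first term is at most $C\eta^{|\alpha|-2}$, by Lemma \ref{lem:swap} and \eqref{eq:omega}. To find its limit, cut $T$ along $\alpha$ and let $s$ be the distance between the two copies of $\alpha$. If $\beta$ is simple and meets $\alpha$ once, standard trigonometry gives
$$
\cosh\frac{\ell(\alpha^j\beta)}2=\cosh\frac s2\,\cosh\frac{j\ell(\alpha)+t}2,\qquad \sinh\frac s2\,\sinh\frac{\ell(\alpha)}2=\cosh\frac{\ell(\partial T)}4,
$$
for a twist $t$ independent of $j$. The two neighbors of $\alpha$ correspond to $j\to+\infty$ and $j\to-\infty$. Hence $\kappa^{(n)}_\alpha\to2\log\cosh(s/2)=\kappa_\alpha$.

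There are $O(m)$ simple closed geodesics of word length $m$, so dominated convergence applies. It shows that $\mu_T$ has finite length and proves the identity for simple closed geodesics. The general case follows by linearity and continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
In Proposition \ref{prop:farey}, replace each summand $\nu$ by $\nu(c)\,c+\nu(d)\,d$. As $|cd|\geq n+2$, the changes between $c$ and $d$ have total mass at most $2(\mu(a)+\mu(b))/(n+2)$. So the mass of any fixed word in $a$ and $b$ changes by $O(1/n)$. It follows that $\mu\in\mathcal S$.

To $\xi=\int\lambda\,dm\in\mathcal S$, associate the convex body $\int[-\lambda/2,\lambda/2]\,dm$ in $H_1(T;\mathbb R)$. This body determines $\xi$, and its area is $\crs(\xi)$. Minkowski's inequality for mixed areas \cite{Schneider} therefore says that $i(\xi,\xi')^2\geq i(\xi,\xi)\,i(\xi',\xi')$ on $\mathcal S$. When the right side is positive, equality holds only for proportional currents. By Lemma \ref{lem:identity},
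$$A^2=i(\mu_T,\mu)^2\geq i(\mu_T,\mu_T)\,i(\mu,\mu)=\ell(\mu_T)\,A.$$
On the other hand $A\leq\ell(\mu_T)$ by \eqref{eq:basic}. So $A=\ell(\mu_T)$ and $\mu=\mu_T$. The optimal current is thus unique, and the convergence of the $\gamma_k$ follows from Theorem \ref{thm:main}(1).

It remains to construct examples, which we do in the manner of Petri and Walker \cite{PW}. The axes of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$ cross at the angle $2\arctan\frac12>\pi/4$. High powers of these matrices generate the group $H<\mathrm{PSL}_2(\mathbb Z)$ of a torus $T$ as in the theorem. The quotient by $H$ of the tree dual to the Farey tessellation is a cubic ribbon graph with finite core.

Keep the $m$-neighborhood of the core. Attach its loose ends to the midpoints of edges, at mutual distance at least $m$, of a finite cubic ribbon graph of girth at least $m$. Every reduced closed path not contained in the core then has at least $m$ edges. Gluing ideal triangles along this graph gives a cusped surface containing $T$. Its cusps have width at least $m$, and its closed geodesics not contained in $T$ have trace greater than $m$.

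Now we use a theorem of Brooks \cite{Brooks}. For every $\varepsilon>0$ there is $m_1$ such that the following holds whenever the cusps have disjoint embedded horoball neighborhoods of perimeter $m_1$. Outside these neighborhoods, the hyperbolic metric of the conformal compactification is $(1+\varepsilon)$-bilipschitz to the cusped metric. Moreover, each of its closed geodesics is homotopic to a closed geodesic of the cusped surface at most $1+\varepsilon$ times as long.

As $m\to\infty$, the compactified surfaces thus contain tori converging to $T$, and the shortest closed geodesic not contained in the torus becomes arbitrarily long. The tori have wider and wider collars, so the genus tends to infinity. For large $m$ the hypotheses hold, and they persist under small deformations.
\end{proof}

\end{document}
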